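# Private Spectral Approximation of Graphs with Polylogarithmic Additive Error

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a polynomial-time $(\varepsilon,\delta)$-edge-private mechanism that, for any weighted graph with Laplacian $L$, outputs a weighted graph whose Laplacian satisfies

$$(1-\gamma)L-\frac{\lambda}{\gamma}I\ \preceq\ \widetilde L\ \preceq\ (1+\gamma)L+\frac{\lambda}{\gamma}I\qquad\text{for all }\gamma\in(0,1],$$

with high probability, where $\lambda=O(\varepsilon^{-1}\log^4(n/\delta))$. For arbitrary weights and maximum unweighted degree $\Delta$, the spectral-norm error is $\widetilde O(\sqrt\Delta/\varepsilon)$. Both bounds are optimal up to logarithmic factors. This settles a question of Liu, Upadhyay and Zou, and improves the recent $\widetilde O((n\Delta)^{1/4})$ bound for unweighted graphs. The theorem holds more generally for sums of positive semidefinite matrices from any finite public dictionary. The proof uses linear sketches whose counters are initialized with Gaussian noise.

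## 1. Introduction

Two nonnegatively weighted graphs on $n$ vertices are *neighbors* if their weight vectors differ by at most 1 in $\ell_1$ norm. We want to release, under $(\varepsilon,\delta)$-differential privacy (DP), a graph whose Laplacian is spectrally close to that of the input.

Let $\Delta$ be the maximum number of edges at a vertex and $d$ the maximum weighted degree. The notation $\widetilde O$ hides logarithmic factors, and $\pm E\preceq C$ means $-C\preceq E\preceq C$.

### 1.1 Previous results

**Spectral approximation.** Gaussian noise gives $\|\widetilde L-L\|=\widetilde O(\sqrt n/\varepsilon)$ [DTTZ14, UUA21]. Liu, Upadhyay and Zou [LUZ24] obtained error $\widetilde O(\Delta)$ for weighted graphs at constant $\varepsilon$. They asked how to close the gap to the lower bound $\Omega(\sqrt{\Delta_{\rm avg}})$ from [EKKL20], where $\Delta_{\rm avg}$ is the average unweighted degree.

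The best later bounds we know are due to Fan, Liu, Peng, Xu and Zou [FLP+26]. For unweighted graphs, constant $\varepsilon$, and any $q\ge\operatorname{polylog}(n/\delta)$, they obtain

$$\widetilde O\Big(\min\Big\{\Delta,\ \ (n\Delta)^{1/4},\ \ \Delta/\sqrt q+n^{1/8}\Delta^{1/2}q^{1/8}+(nq)^{1/4}\Big\}\Big).$$

For $\Delta\le n^{1/4}$, this does not improve on outputting the empty graph. They also prove an $\Omega(\sqrt n)$ lower bound for graphs of constant average degree.

**Cut approximation.** Cuts test the Laplacian only on $0/1$ vectors. With relative error $\gamma$ allowed, the additive error achievable in polynomial time fell from $n^{5/4+o(1)}$ [ACD+25] to $n^{13/12+o(1)}$ [FLP+26], then to $O(n\log^7n)$ [EKK+26], and finally to the optimal $\Theta(n\log n/(\varepsilon\gamma))$ [LM26]. These bounds charge the same additive error to every cut, however few vertices it separates. They are not spectral guarantees.

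### 1.2 New results

Let $A_1,\dots,A_N$ be public positive semidefinite $n\times n$ matrices with $\operatorname{tr}A_i\le1$. Put

$$\Sigma(x)=\sum_i x_iA_i .$$

Inputs $x,x'\in\mathbb R_{\ge0}^N$ are neighbors if $\|x-x'\|_1\le1$. Throughout, $\varepsilon\in(0,1]$, $\delta,\beta\in(0,1/2)$, and

$$\ell=10+\Big\lceil\log_2\frac{nN}{\beta\delta}\Big\rceil,\qquad H=\frac{8\ell}{\varepsilon}.$$

We write $x\wedge H$ for the vector with entries $\min(x_i,H)$.

**Theorem 1.** There is an $(\varepsilon,\delta)$-DP mechanism, running in time $\operatorname{poly}(n,N,\ell)$, that maps any $x\in\mathbb R_{\ge0}^N$ to some $\tilde x\in\mathbb R_{\ge0}^N$ with the following guarantee. With probability at least $1-\beta$, simultaneously for all $\gamma\in(0,1]$,

$$\pm\big(\Sigma(\tilde x)-\Sigma(x)\big)\ \preceq\ \gamma\,\Sigma(x\wedge H)+\frac\lambda\gamma I\ \preceq\ \gamma\,\Sigma(x)+\frac\lambda\gamma I,\qquad \lambda=O(\ell^4/\varepsilon).$$

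Running time is measured in real arithmetic, with elementary functions, Gaussian sampling and symmetric eigendecomposition as primitives.

**Corollary 2.** Let $N=\binom n2$. A polynomial-time $(\varepsilon,\delta)$-DP mechanism maps any nonnegatively weighted graph to another such graph. With probability at least $1-\beta$, the following hold for all $\gamma\in(0,1]$.

1. $\pm(\widetilde L-L)\preceq\gamma L+O\big(\ell^4/(\varepsilon\gamma)\big)I$.
2. $\|\widetilde L-L\|=O\big(\min\{\ell^2\sqrt{d/\varepsilon},\ \ell^{5/2}\sqrt\Delta/\varepsilon\}+\ell^4/\varepsilon\big)$.
3. For every vertex set $S$, the cut weights satisfy $|\tilde w(S)-w(S)|\le\gamma w(S)+O\big(|S|\,\ell^4/(\varepsilon\gamma)\big)$.

The mechanism is not given $d$, $\Delta$ or $\gamma$.

Parts 1 and 2 are tight up to logarithmic factors (Section 7). Hence the answer to the question of [LUZ24] is $\widetilde\Theta(\sqrt\Delta/\varepsilon)$. We know of no earlier mechanism, even an inefficient one, that achieves part 1 with additive term $n^{o(1)}I$ at $\gamma=1/2$. Part 3 replaces $n$ by $|S|$ in the cut bounds. On balanced cuts, it is weaker than [LM26] by a factor $\ell^3$.

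### 1.3 Approach and credit

Zhao et al. [ZQR+22] make a linear sketch private by initializing its counters with Gaussian noise. The sketch can then be queried at every item of the universe, with a uniform bound on the added error. Adding a fixed offset makes that error one-sided.

We apply this idea in preprocessing (Step A), and our sketch of a *witness of the current error* has a similar form and uses a similar offset. The proof has three steps.

1. **Sketch the witness (Section 3).** The initial noise is kept separate from the witness, and its mean contribution is subtracted at query time. The regularizer needed for privacy then causes no error proportional to the dimension.
2. **Publish an error certificate (Section 4).** Uniform one-sided estimates give public vectors $y,z$ with $\pm\Sigma(u-y)\preceq2\rho I+\Sigma(z)$, where $u$ is the rescaled data and $z$ has small total mass. The matrix $\Sigma(z)$ may have large eigenvalues, but their directions are public.
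3. **Boost over directions (Sections 5 and 6).** We steer successive certificates so that every direction is good in most of them. Any vector consistent with all the certificates is then spectrally accurate.

Several ingredients come from other work. The privacy of Gaussian sketches with a covariance floor is due to [BBDS12]. Sampling from the optimizer of a log-determinant-regularized program is due to [EKKL20], and Lemma 4 adapts their stability argument. That method also underlies the cut algorithms of [FLP+26, EKK+26, LM26]. The last two remove large weights by noisy thresholding, and [LM26] accounts for privacy over a public partition of the edges; we do both.

We also use private multiplicative weights [HR10], private boosting [DRV10], matrix multiplicative weights [AK07], and recursive preconditioning [KLM+14, KLSU19]. The new components are the dimension-free public certificate and its boosting.

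## 2. Preliminaries

Write $\langle A,B\rangle=\operatorname{tr}(AB)$ and $\|\cdot\|$ for the operator norm. Powers of vectors are coordinatewise. Note that $\|\Sigma(r)\|\le\|r\|_1$. We repeatedly use

$$\ln(1+t)\ge t-t^2\qquad(|t|\le1/2).\tag{1}$$

We also use the Golden–Thompson inequality: $\operatorname{tr}e^{A+B}\le\operatorname{tr}(e^Ae^B)$ for symmetric $A,B$.

Let $D_\alpha$ denote Rényi divergence of order $\alpha>1$. We need three standard facts [Mir17].

* $D_\alpha\big(\mathcal N(a,\sigma^2I)\,\|\,\mathcal N(a',\sigma^2I)\big)=\alpha\|a-a'\|_2^2/(2\sigma^2)$.
* Fix two inputs. If the $k$-th release has divergence at most $\varepsilon_k$ given any common history, then the whole transcript has divergence at most $\sum_k\varepsilon_k$.
* Divergence at most $\varepsilon'$ for all ordered neighboring pairs implies $\big(\varepsilon'+\frac{\ln(1/\delta)}{\alpha-1},\delta\big)$-DP.

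## 3. A noise-initialized sketch of the error

In Sections 3 and 4, fix a set $B\subseteq[N]$ and a number $\rho\ge4$. Coefficient vectors, and sums over $i$, are indexed by $B$.

For $W\succeq0$, let $g_i(W)=\langle A_i,W\rangle\ge0$. For $r\in\mathbb R^B$, define

$$\Psi(W)=\rho\big(\operatorname{tr}W-\ln\det(I+W)\big)+\frac1{\ell+1}\sum_i g_i(W)^{\ell+1},$$

$$F(r)=\max_{W\succeq0}\ \big\{\langle r,g(W)\rangle-\Psi(W)\big\}.$$

The function $\Psi$ is strictly convex and nonnegative, and $\Psi(0)=0$. Each term $r_ig_i-g_i^{\ell+1}/(\ell+1)$ is bounded above on $g_i\ge0$. Also, $\operatorname{tr}W-\ln\det(I+W)\to\infty$ as $\|W\|\to\infty$. So there is a unique maximizer $W(r)$, which we call the *witness*. The function $F$ is nonnegative, and it is convex as a maximum of affine functions.

**Lemma 3.** Let $r\in[-1,1]^B$ and $g=g(W(r))$. Then:

* (a) $\Sigma(r)\preceq\rho I+\Sigma(g^\ell)$.
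* (b) $\sum_i g_i^{\ell+1}\le\langle r,g\rangle$, and $F(r)\le\langle r,g\rangle\le F(2r)$.
* (c) $0\le g_i\le2$ for every $i$.

*Proof.* Write $W=W(r)$. The gradient of the objective at $W$ is

$$G=\Sigma(r)-\rho\big(I-(I+W)^{-1}\big)-\Sigma(g^\ell).$$

Optimality gives

$$\langle G,V-W\rangle\le0\qquad\text{for all }V\succeq0.\tag{2}$$

Taking $V=W+ff^\top$ for arbitrary $f$ shows that $G\preceq0$. This gives (a).

Taking $V=0$ gives $\langle G,W\rangle\ge0$. Since $\langle I-(I+W)^{-1},W\rangle\ge0$, the first claim of (b) follows. Next, $F(r)\le\langle r,g\rangle$ because $\Psi\ge0$. Using $W$ as a candidate for $2r$ gives

$$F(2r)\ge\langle r,g\rangle+F(r)\ge\langle r,g\rangle .$$

Finally, (b) gives $\|g\|_\infty^{\ell+1}\le N\|g\|_\infty$. Since $N\le2^\ell$, (c) follows. ∎

A **sketch of $r$** is the random vector

$$\xi=\xi_0+W(r)^{1/2}\xi_1\ \sim\ \mathcal N(0,I+W(r)),$$

where $\xi_0,\xi_1$ are independent standard Gaussian vectors that are not released. This is a random linear sketch of $W(r)^{1/2}$ whose counters are initialized to the noise $\xi_0$. Its answer to query $i$ is

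$$\hat g_i=\xi^\top A_i\xi-\operatorname{tr}A_i .$$

**Lemma 4 (privacy).** Let $r,r'\in[-1,1]^B$ and $s=\|r-r'\|_1$. If $\alpha>1$ and $9\alpha s\le\rho$, then the sketches of $r'$ and $r$ have order-$\alpha$ divergence at most $9\alpha s^2/\rho^2$.

*Proof.* Let $X=I+W(r)$ and $X'=I+W(r')$, with corresponding vectors $g,g'$. Let $\nu_k$ be the eigenvalues of $Y=X^{-1/2}X'X^{-1/2}$. Define $\kappa\ge0$ by

$$\kappa^2=\sum_k\frac{(\nu_k-1)^2}{\nu_k}=\langle X'-X,\ X^{-1}-X'^{-1}\rangle .$$

Apply (2) at each optimizer, with the other optimizer as $V$, and add the two inequalities. This gives

$$\rho\kappa^2+\sum_i\big((g_i')^\ell-g_i^\ell\big)(g_i'-g_i)\le\langle r'-r,\ g'-g\rangle .$$

Every term of the sum is nonnegative, so $\rho\kappa^2\le s\|g'-g\|_\infty$.

Fix $i$. Let $a_k\ge0$ be the diagonal entries of $X^{1/2}A_iX^{1/2}$ in an orthonormal eigenbasis of $Y$. By Lemma 3(c),

$$\sum_k a_k=\langle A_i,X\rangle\le3,\qquad\sum_k a_k\nu_k=\langle A_i,X'\rangle\le3 .$$

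Since $|\nu_k-1|\le\kappa\sqrt{\nu_k}$, Cauchy–Schwarz gives

$$|g_i'-g_i|=\Big|\sum_k a_k(\nu_k-1)\Big|\le\kappa\sum_k a_k\sqrt{\nu_k}\le3\kappa .$$

Hence $\kappa\le3s/\rho\le1/3$, which forces every $\nu_k\le2$. Putting $t_k=\nu_k-1$, we obtain

$$\sum_k t_k^2\le2\kappa^2\le18s^2/\rho^2,\qquad\alpha|t_k|\le\sqrt{18}/9<1/2 .$$

Divergence is invariant under invertible linear maps and additive over independent coordinates. A Gaussian integral and (1) therefore give

$$D_\alpha\big(\mathcal N(0,X')\,\|\,\mathcal N(0,X)\big)=\sum_k\Big[-\frac{\ln(1+t_k)}2-\frac{\ln(1-(\alpha-1)t_k)}{2(\alpha-1)}\Big]\le\frac\alpha2\sum_k t_k^2\le\frac{9\alpha s^2}{\rho^2}.\qquad∎$$

**Lemma 5 (accuracy).** Let $r\in[-1,1]^B$ and $g=g(W(r))$. Then $\mathbb E\hat g_i=g_i$, and

$$\mathbb E\,e^{\theta(\hat g_i-g_i)}\le e^{18\theta^2}\qquad(|\theta|\le1/12).$$

For $0<t\le3$, the average answer of $T$ independent sketches differs from $g_i$ by more than $t$ with probability at most $2e^{-Tt^2/72}$.

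*Proof.* Let $X=I+W(r)$, and let $a_k\ge0$ be the eigenvalues of $X^{1/2}A_iX^{1/2}$. They sum to $\operatorname{tr}A_i+g_i\le3$. The variable $\hat g_i-g_i$ is distributed as $\sum_k a_k(\chi_k^2-1)$, with independent standard Gaussians $\chi_k$.

For $|p|\le1/4$, inequality (1) gives

$$\ln\mathbb E\,e^{p(\chi^2-1)}=-p-\tfrac12\ln(1-2p)\le2p^2 .$$

Summing with $p=\theta a_k$ proves the moment bound. The tail bound is Chernoff's bound with $\theta=\pm t/36$. ∎

## 4. An estimate with a public error certificate

The next procedure takes private data $u\in[0,1]^B$ and an integer $T\ge2304\,\ell^3$. Put $\theta=\sqrt{\ell/T}\le1/12$. Every sketch uses fresh randomness.

**Procedure Certify$(B,u,T,\rho)$.**

1. Set $y_i^1=1/N$ for all $i$. For $t=1,\dots,T$, release one sketch of $u-y^t$ and one of $y^t-u$. Let $\hat h_i^t$ be the first sketch's answer to query $i$ minus the second's. Set
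$$y_i^{t+1}=\min\big\{1,\ y_i^t\exp(\theta\hat h_i^t-40\theta^2)\big\}.$$
2. Set $y=\frac1T\sum_{t=1}^Ty^t$. For each sign, release $T$ sketches of $\pm(u-y)/2$, and let $\bar g_i^\pm$ be their average answer. Add an offset:
$$\tilde g_i^\pm=\max\Big\{0,\ \bar g_i^\pm+\frac1{4\ell}\Big\}.$$
3. Return $y$ and $z=2(\tilde g^+)^\ell+2(\tilde g^-)^\ell$.

The procedure accesses $u$ only through $4T$ sketches of vectors in $[-1,1]^B$.

**Lemma 6.** There is an event $\mathcal G$, of probability at least $1-4|B|e^{-2\ell}$, on which

$$\pm\Sigma(u-y)\preceq2\rho I+\Sigma(z).\tag{3}$$

Moreover, $\mathbb E\big[\|z\|_1\mathbf 1_{\mathcal G}\big]\le500\,\theta\|u\|_1+12$.

*Proof.* Put $m=\|u\|_1$.

*Progress in step 1.* Let $r^t=u-y^t$ and $h^t=g(W(r^t))-g(W(-r^t))$. By Lemma 3,

$$|h_i^t|\le2,\qquad\langle h^t,r^t\rangle\ge F(r^t)+F(-r^t).\tag{4}$$

Let $\mathbb E_t$ denote expectation given the history before iteration $t$. The two sketches in that iteration are conditionally independent. Lemma 5 and (1) give

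$$\mathbb E_t\exp(\theta\hat h_i^t-40\theta^2)\le\exp(\theta h_i^t-4\theta^2)\le1+\theta h_i^t .$$

Define $\phi_i(a)=a-u_i\ln a$. This function is nonnegative on $(0,1]$. It is nondecreasing on $[1,\infty)$, so capping its argument at 1 does not increase it. Hence

$$\mathbb E_t\,\phi_i(y_i^{t+1})\le\phi_i(y_i^t)-\theta h_i^tr_i^t+40\theta^2u_i .$$

Initially $\sum_i\phi_i(1/N)\le1+m\ell$. Summing over $i$ and $t$ gives

$$\frac1T\sum_t\mathbb E\langle h^t,r^t\rangle\le\frac{1+m\ell}{\theta T}+40\theta m\le1+41\theta m .$$

By (4) and the convexity of $F$,

$$\mathbb E\big[F(u-y)+F(y-u)\big]\le1+41\theta m.\tag{5}$$

*Validity of the certificate.* Let $g^\pm=g\big(W(\pm(u-y)/2)\big)$. Let $\mathcal G$ be the event that $|\bar g_i^\pm-g_i^\pm|\le1/(4\ell)$ for all $i$ and both signs. By Lemma 5, applied conditionally on $y$, it fails with probability at most

$$4|B|e^{-T/(1152\ell^2)}\le4|B|e^{-2\ell}.$$

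On $\mathcal G$ the estimates are one-sided:

$$g_i^\pm\le\tilde g_i^\pm\le g_i^\pm+\frac1{2\ell}.$$

The left inequality and Lemma 3(a) give (3).

*Size of the certificate.* The right inequality gives

$$(\tilde g_i^\pm)^\ell\le(1+1/\ell)^\ell\max\{g_i^\pm,1/2\}^\ell\le2e\,(g_i^\pm)^{\ell+1}+e\,2^{-\ell}.$$

By Lemma 3(b), $\sum_i(g_i^\pm)^{\ell+1}\le F(\pm(u-y))$. Thus, on $\mathcal G$,

$$\|z\|_1\le4e\big(F(u-y)+F(y-u)\big)+4eN2^{-\ell}.$$

The right side is always nonnegative. By (5), its expectation is at most $11(1+41\theta m)+1\le500\theta m+12$. ∎

## 5. The mechanism

Put $c=2^{15}$, $\Lambda=c^2\ell^3$, $J=8\ell$, and $k_0=6+\lceil\frac12\log_2N\rceil$.

The mechanism maintains a public convex set $\mathcal K\subseteq[0,1]^N$, described by linear matrix inequalities. The routine $\operatorname{Find}(\mathcal K)$ runs the ellipsoid method for enough steps to find a point of $\mathcal K$ whenever $\mathcal K$ has volume at least $N^{-N}$. This takes polynomial time [GLS88]. If it finds no point, it returns $0$.

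**Step A: reduce to bounded data.** Initialize $N$ counters independently from $\mathcal N(-H/2,\ 6\ell/\varepsilon^2)$. Add $x_i$ to counter $i$ and release the counters. Let $b_i$ be the positive part of counter $i$. Define the private vector $u$ by clipping each $(x_i-b_i)/H$ to $[0,1]$. Set $\mathcal K=[0,1]^N$.

**Step B: phases.** For $\eta=2^{-k_0},2^{-k_0+1},\dots,2^{-6}$, in this order, set

$$T=\Lambda/\eta^2,\qquad\rho=8\sqrt{\ell T},\qquad v_0=\operatorname{Find}(\mathcal K),\qquad M=\Sigma(v_0)+TI,\qquad U_0=0.$$

Within a phase, write $\overline E=M^{-1/2}EM^{-1/2}$ for any symmetric $E$. The phase consists of the following rounds $j=1,\dots,J$.

1. Set $\mu=e^{U_{j-1}}/\operatorname{tr}e^{U_{j-1}}$ and $\tau_i=\langle\mu,\overline{A_i}\rangle$. Since $M\succeq TI$, we have $\tau_i\in[0,1/T]$.
2. Partition $[N]$ into buckets $B_0,\dots,B_{\ell-1}$. Index $i$ goes to $B_a$ for the largest $a\le\ell-1$ with $\tau_i\le2^{-a}/T$.
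3. Run Certify$(B_a,u|_{B_a},T,\rho)$ on each nonempty bucket. Concatenate the outputs into $y^{(j)},z^{(j)}\in\mathbb R_{\ge0}^N$.
4. Set $C_j=(2\ell\rho+1)I+\Sigma(z^{(j)})$, and update
$$\mathcal K\leftarrow\mathcal K\cap\big\{v:\ \pm\Sigma(v-y^{(j)})\preceq C_j\big\}.$$
5. Let $Q_j$ be the orthogonal projection onto the span of the eigenvectors of $\overline{C_j}$ with eigenvalue greater than $\eta$. Set $U_j=U_{j-1}+Q_j$.

**Step C: output.** Return $\tilde x=b+H\cdot\operatorname{Find}(\mathcal K)$.

There are at most $\ell$ phases, and hence at most $8\ell^2$ rounds.

## 6. Proof of Theorem 1

We first analyze the mechanism with exact witnesses $W(r)$. Section 6.4 removes this assumption.

### 6.1 Privacy

Let the transcript consist of the counters and all sketches. The buckets, the iterates $y^t$, the certificates, the set $\mathcal K$ and the output are functions of the transcript so far. Fix neighbors $x,x'$, and let $\alpha=1+2\ell/\varepsilon\le3\ell/\varepsilon$.

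Step A has divergence at most $\alpha\varepsilon^2/(12\ell)\le\varepsilon/4$. Given its outcome, $\|u-u'\|_1\le1/H$, because clipping is a contraction.

Fix any history before a round. It determines the buckets. Put $s_a=\|(u-u')|_{B_a}\|_1$. Then

$$\sum_a s_a^2\le H^{-2},\qquad9\alpha s_a\le27/8\le\rho .$$

Given a common history, the two vectors sketched at any step in bucket $a$ differ by at most $s_a$ in $\ell_1$ norm. By Lemma 4, the round has divergence at most

$$\sum_a4T\cdot\frac{9\alpha s_a^2}{64\,\ell T}\le\frac{9\alpha}{16\,\ell H^2}.$$

All rounds together contribute at most $9\ell\alpha/(2H^2)\le27\varepsilon/128<\varepsilon/4$.

The total divergence is therefore at most $\varepsilon/2$. Since $\ln(1/\delta)/(\alpha-1)\le\varepsilon/2$, the mechanism is $(\varepsilon,\delta)$-DP. No accuracy event was used in this argument.

### 6.2 One phase

For a round $j$, let $\mathcal G_j$ be the intersection over its buckets of the events from Lemma 6. Given any history, $\mathcal G_j$ fails with probability at most $4Ne^{-2\ell}$.

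**Lemma 7.** Condition on any history before a phase for which $\Sigma(u)\preceq2M$. With probability at least $1-ne^{-\ell}$, at the end of the phase,

$$\pm\Sigma(v-v')\preceq4\eta M\qquad\text{for all }v,v'\in\mathcal K .$$

*Proof.* *Each certificate is small on average under $\mu$.* Condition on the history before round $j$. The hypothesis gives

$$\sum_i\tau_iu_i=\langle\mu,\overline{\Sigma(u)}\rangle\le2 .$$

For $i\in B_a$, the bucket rule gives

$$\tau_i\le2^{-a}/T\le2\tau_i+2^{1-\ell}/T .$$

Using Lemma 6 in each bucket, and $500\theta N2^{1-\ell}\le1$, we obtain

$$\begin{aligned}
\mathbb E\big[\langle\mu,\overline{C_j}\rangle\mathbf 1_{\mathcal G_j}\big]
&\le\frac{2\ell\rho+1}T+\sum_a\frac{2^{-a}}T\big(500\theta\,\|u|_{B_a}\|_1+12\big)\\
&\le\frac{2\ell\rho+1}T+1000\theta\sum_i\tau_iu_i+\frac{25}T\\
&\le\frac{2\ell\rho+26}T+2000\theta .
\end{aligned}$$

Our parameters satisfy $2\ell\rho/T=16\eta/c$, $26/T\le\eta/c$, and $\theta=\eta/(c\ell)\le\eta/(10c)$. The bound is thus at most $217\eta/c\le\eta/100$.

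Since $Q_j\preceq\overline{C_j}/\eta$ and $Q_j\preceq I$,

$$\mathbb E\langle\mu,Q_j\rangle\le\frac1{100}+4Ne^{-2\ell}\le\frac1{50}.\tag{6}$$

*No direction is bad too often.* As $Q_j$ is a projection, $e^{Q_j}=I+(e-1)Q_j$. Golden–Thompson gives

$$\operatorname{tr}e^{U_j}\le\big(1+(e-1)\langle\mu,Q_j\rangle\big)\operatorname{tr}e^{U_{j-1}}.$$

Applying (6) in each round yields $\mathbb E\operatorname{tr}e^{U_J}\le n\,e^{(e-1)J/50}$. By Markov's inequality,

$$\Pr\big[\|U_J\|>J/6\big]\le n\,e^{-J(1/6-(e-1)/50)}\le ne^{-J/8}=ne^{-\ell}.$$

Assume from now on that $\|U_J\|\le J/6$.

*Combining the certificates.* Let $P_j=I-Q_j$. Every symmetric $Z$ satisfies

$$Z=P_jZP_j+Q_jZ+ZQ_j-Q_jZQ_j .$$

Average this identity over $j$. Each of the last three averaged terms has norm at most $\|Z\|\,\|U_J\|/J\le\|Z\|/6$. For the final term, this follows from $\pm Q_jZQ_j\preceq\|Z\|Q_j$. Therefore

$$\|Z\|\le2\max_j\|P_jZP_j\|.\tag{7}$$

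For $v,v'\in\mathcal K$, take $Z=\overline{\Sigma(v-v')}$. The constraint from round $j$ gives $\pm Z\preceq2\overline{C_j}$. By the definition of $Q_j$, we have $P_j\overline{C_j}P_j\preceq\eta I$. So $\|P_jZP_j\|\le2\eta$ for every $j$, and (7) gives $\|Z\|\le4\eta$. ∎

### 6.3 Accuracy

We exclude three bad events:

* Some counter is initialized outside $[-H,0]$. By the Gaussian tail bound, this has probability at most $2Ne^{-\ell}$.
* Some $\mathcal G_j$ fails in some phase. This has probability at most $32N\ell^2e^{-2\ell}$.
* In some phase, the hypothesis of Lemma 7 holds and its conclusion fails. This has probability at most $\ell ne^{-\ell}$.

Since $\ell e^{-\ell}\le2^{-\ell}$, their total probability is at most $35nN2^{-\ell}\le\beta$. Assume none occurs.

The offset in Step A gives $\max\{0,x_i-H\}\le b_i\le x_i$. Thus no clipping takes place, and

$$x=b+Hu,\qquad0\le Hu\le x\wedge H.\tag{8}$$

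Summing (3) over the buckets gives $\pm\Sigma(u-y^{(j)})\preceq C_j-I$ in every round. Hence $\mathcal K$ always contains every $v\in[0,1]^N$ with $\|v-u\|_\infty\le1/N$. In particular, $u\in\mathcal K$, the volume of $\mathcal K$ is at least $N^{-N}$, and every call to Find succeeds.

We claim that at the start of each phase,

$$\pm\Sigma(v_0-u)\preceq\tfrac12\big(\Sigma(u)+TI\big).\tag{9}$$

In the first phase, this holds because $T\ge2N$. Suppose it holds in some phase. Then

$$\tfrac12\big(\Sigma(u)+TI\big)\preceq M\preceq\tfrac32\big(\Sigma(u)+TI\big).$$

So Lemma 7 applies, and at the end of the phase every $v\in\mathcal K$ satisfies

$$\pm\Sigma(v-u)\preceq6\eta\big(\Sigma(u)+TI\big)=6\eta\,\Sigma(u)+\frac{6\Lambda}\eta I.\tag{10}$$

The next phase replaces $T$ by $T/4$. Since $24\eta\le1/2$, (10) implies (9) for that phase. This proves the claim.

The set $\mathcal K$ only shrinks, so the point $v$ found in Step C satisfies (10) for every phase. Let $\eta_0=2^{-k_0}$, and fix $\gamma\in(0,1]$.

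* If $\gamma\ge6\eta_0$, use the largest phase value $\eta\le\gamma/6$. Either $\eta=1/64$ or $2\eta>\gamma/6$, so $\eta\ge\gamma/64$.
* If $\gamma<6\eta_0$, use the first phase. There $\Sigma(u)\preceq NI\preceq\frac T2I$, so the right side of (10) is at most $(9\Lambda/\eta_0)I\preceq(54\Lambda/\gamma)I$.

In both cases,

$$\pm\Sigma(v-u)\preceq\gamma\,\Sigma(u)+\frac{384\Lambda}\gamma I .$$

Multiply by $H$ and use (8). This proves the accuracy claim with $\lambda=384\Lambda H=O(\ell^4/\varepsilon)$.

### 6.4 Running time

The largest value of $T$ is $O(N\ell^3)$, so the mechanism draws $O(N\ell^6)$ sketches. It remains to compute the witnesses.

For $r\in[-1,1]^B$, Lemma 3(c) and $F(r)\ge0$ give $\Psi(W(r))\le\langle r,g\rangle\le2N$. Since $t-\ln(1+t)\ge(t-1)/2$ for $t\ge0$, it follows that $\|W(r)\|\le5N$.

On $\{0\preceq W\preceq5NI\}$, the objective is strongly concave in Frobenius norm, with modulus at least $(1+5N)^{-2}$. Its values there are bounded in absolute value by $2^{\operatorname{poly}(\ell)}$. The ellipsoid method therefore finds $\widetilde W\succeq0$ with $\|\widetilde W-W(r)\|_F\le\zeta$ in time $\operatorname{poly}(n,N,\ell,\log(1/\zeta))$.

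Both $I+W(r)$ and $I+\widetilde W$ dominate $I$. The corresponding Gaussians thus have Kullback–Leibler divergence $O(\zeta^2)$, and total variation distance $O(\zeta)$ by Pinsker's inequality.

Take $\zeta$ to be a small constant times $\beta\delta/(N\ell^6)$. On every input, the implemented mechanism is then within total variation distance $\beta\delta$ of the exact one. It is $(\varepsilon,5\delta)$-DP and fails with probability at most $2\beta$. Rescaling $\delta$ and $\beta$ changes $\ell$ by $O(1)$ and enlarges $H$ by a factor at most 2. Since $x\wedge2H\le2(x\wedge H)$, applying the guarantee with $\gamma/2$ absorbs this change into $\lambda$. Theorem 1 follows. ∎

## 7. Consequences and optimality

**Proof of Corollary 2.** For each vertex pair, take $A_{\{a,b\}}=\frac12(e_a-e_b)(e_a-e_b)^\top$. A graph with weight vector $w$ then has $L=2\Sigma(w)$, so part 1 is immediate.

For any $p\ge0$,

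$$\min_{0<\gamma\le1}\big(\gamma p+\lambda/\gamma\big)\le2\sqrt{\lambda p}+2\lambda .$$

A Laplacian has norm at most twice its maximum weighted degree, so $\|\Sigma(w\wedge H)\|\le\min\{d,\Delta H\}$. Taking this bound as $p$ gives part 2. Part 3 is part 1 evaluated at the indicator vector of $S$. ∎

Four further consequences follow directly.

* **Sparse output.** Applying a spectral sparsifier [BSS12] to the output leaves $O(n/\gamma^2)$ edges. Part 1 continues to hold for that $\gamma$, up to constant factors.
* **Purely multiplicative error.** Both Laplacians annihilate the constant vector. So if the second-smallest eigenvalue of $L$ is at least $2\lambda/\gamma^2$, then $(1-2\gamma)L\preceq\widetilde L\preceq(1+2\gamma)L$.
* **Edge expansion.** By part 3 with $\gamma=1/2$, running [ARV09] on the output finds a set of edge expansion $O(\sqrt{\log n})\cdot(\mathrm{OPT}+\lambda)$ in the input graph. The corresponding application in [EKK+26] is restricted to balanced cuts.
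* **Covariance release.** Suppose records come from a public set of $N$ vectors $a_i$ in the unit ball, and take $A_i=a_ia_i^\top$. The unnormalized second-moment matrix $\Sigma$ is released with operator-norm error $O(\sqrt{\lambda\|\Sigma\|}+\lambda)$. The dimension enters only logarithmically, and no eigengap or incoherence assumption is needed.

For completeness, we prove the matching lower bounds. The argument is a weighted form of the hidden-star reconstruction in [FLP+26].

**Proposition 8.** Let $\delta\le\varepsilon/100$, $1\le k<n$ and $q=\lfloor1/\varepsilon\rfloor$. No $(\varepsilon,\delta)$-DP mechanism achieves $\|\widetilde L-L\|\le q\sqrt k/8$ with probability at least $0.9$ on every star with at most $k$ edges, each of weight $q$.

*Proof.* Choose $s\in\{0,1\}^k$ uniformly. Join a center $0$ to vertex $i$ with weight $qs_i$. Decode $\hat s_i$ by rounding $-\widetilde L_{0i}/q$ to the nearer of $0$ and $1$.

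Flipping one bit changes the input by $q$. Group privacy makes the two output distributions $(1,0.03)$-indistinguishable, since $q\varepsilon\le1$ and $qe\delta\le0.03$. Hence

$$\Pr[\hat s_i\ne s_i]\ge\frac{0.97}{1+e}>\frac14\qquad\text{for every }i.$$

When the claimed error bound holds, row $0$ of $\widetilde L-L$ has squared length at most $q^2k/64$. Each wrong bit contributes at least $q^2/4$, so at most $k/16$ bits are wrong. The expected fraction of wrong bits is then at most $1/16+0.1<1/4$, a contradiction. ∎

These stars have $\Delta\le k$ and $d\le kq$. Thus the terms $\sqrt\Delta/\varepsilon$ and $\sqrt{d/\varepsilon}$ in part 2 are necessary, the latter in the range $1/\varepsilon\le d\le n/\varepsilon$.

For part 1, suppose a mechanism guarantees $\pm(\widetilde L-L)\preceq\gamma L+aI$ with probability at least $0.9$, where $n^{-1/2}\le\gamma\le1/32$. Take $k=\lfloor(32\gamma)^{-2}\rfloor$. On the stars above, its error is at most

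$$2\gamma kq+a\le q\sqrt k/16+a .$$

Proposition 8 then forces $a\ge q\sqrt k/16=\Omega(1/(\varepsilon\gamma))$.

We have not determined the optimal power of the logarithm, and our mechanism does not give pure differential privacy.
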